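\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{The Optimal Regularity of the Root Barrier for Stable Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

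\begin{document}
\maketitle

\begin{abstract}
We determine the regularity of Root's barrier for transient isotropic $\alpha$-stable processes in any dimension. Where the barrier is positive and the target has a positive continuous density, the barrier is finite and inherits the modulus of continuity of the density. If the density is $C^{1,1}$, the barrier is semiconvex, of class $C^{1,1}$ for $\alpha<1$, and of class $C^{1,1/2}$ for $1\le\alpha<2$. There is no exceptional set, and neither class can be improved, even for smooth densities. In particular, we obtain the regularity of the interface in the nonlocal supercooled Stefan problem. The proof is probabilistic. It estimates, scale by scale, the loss incurred by using an optimal stopping rule from a shifted starting point.
\end{abstract}

\section{Introduction}

Let $X$ be the isotropic $\alpha$-stable process in $\R^d$, with $0<\alpha<2$ and $d>\alpha$. For measures $\mu$ and $\nu$ on $\R^d$, the Skorokhod embedding problem asks for a stopping time $T$ with
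\begin{equation}\tag{SEP}
X_0\sim\mu\quad\text{and}\quad X_T\sim\nu .
\end{equation}
Root's solution \cite{Root} stops when $(t,X_t)$ first hits a barrier, that is, the epigraph of a function $r:\R^d\to[0,\infty]$. Rost \cite{Rost} proved that it has minimal residual expectation. For one-dimensional diffusions the barrier is the contact set of an obstacle problem \cite{CW}. Gassiat, Oberhauser and Zou \cite{GOZ} established existence and such a free boundary characterisation for a large class of Markov processes, and computed barriers for stable processes. Their theorem produces a finely closed set, and so leaves open what kind of function $r$ is.

For Brownian motion a good deal is known. In one dimension, Bayraktar and Bernhardt \cite{BB} gave conditions for $r$ to be finite and continuous. When $\nu$ has constant density, $r$ is the freezing time of the supercooled Stefan problem. It is then $C^1$, by work of Munoz \cite{Mun} for $d=1$ and of Engelstein, Kim and Munoz \cite{EKM} in all dimensions. For stable processes, Chu, Kim, Kim and Nam \cite{CKKN} used Root's embedding to solve the nonlocal supercooled Stefan problem, and showed that the barrier is closed. They point out that no regularity of the interface is known, and suggest that the jumps may make it very irregular.

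The theory of parabolic nonlocal obstacle problems \cite{CF,BFR,RT,FRS} is built around solutions that \emph{increase} in time, as for American options. In that setting the free boundary is $C^{1,\gamma}$ for some $\gamma>0$ when $\alpha<1$ \cite{RT}, and near its regular points when $\alpha\ge1$ \cite{BFR,FRS}. The recent preprint \cite{Opt} studies higher regularity near regular points for $\alpha>1$, and finds that it is in general no better than $C^{5/2}$ in time. In Root's problem the solution \emph{decreases} in time. The contact set can then nucleate, and can gain positive volume in an instant.

\paragraph{Contribution.}
Theorem~\ref{thm:main} gives the optimal interior regularity of $r$ for every $\alpha\in(0,2)$: it is $C^{1,1}$ for $\alpha<1$ and $C^{1,1/2}$ for $\alpha\ge1$. This includes the points of nucleation, collision and extinction. The initial law is arbitrary, and regularity of the target is needed only near the point considered.

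The limit on the regularity is a nonlocal effect. A flat piece of the barrier at height $t_0$ is felt, through the jumps, at distant points of the level set $\{r=t_0\}$. The strength of the effect is set by the persistence exponent of the process at the boundary, which is the universal exponent $1/2$ when $\alpha>1$.

The main new tool is Proposition~\ref{prop:key}, a superlinear inequality for the oscillation of $\nabla r$ that remains useful as $\nabla r\to0$. Some auxiliary steps adapt known ideas. Deducing Lipschitz regularity from directional monotonicity goes back to Caffarelli \cite{Caf}, and deducing differentiability from quotients of derivatives to Athanasopoulos and Caffarelli \cite{AC}. Lemma~\ref{lem:upper} is a parabolic version of an estimate of Bogdan, Kulczycki and Kwa\'snicki \cite{BKK}. Local semiconvexity estimates for solutions of nonlocal obstacle problems were obtained by a different method in \cite{RTW}.

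\paragraph{Outline.}
Section~\ref{sec:not} fixes notation and recalls the free boundary characterisation. Section~\ref{sec:main} states the main result, and Section~\ref{sec:proof} proves the regularity assertions. Section~\ref{sec:ex} constructs the examples that show optimality. Appendix~\ref{app} lists the standard facts (A1)--(A4) on stable processes that we use.

\section{Notations and assumptions}\label{sec:not}

The process $X$ has generator $L=-(-\Delta)^{\alpha/2}$, L\'evy density $J(y)=c|y|^{-d-\alpha}$ and transition density $p_t\le Ct^{-d/\alpha}$. The potential of a measure is $U\mu=k*\mu$, where $k(y)=c|y|^{\alpha-d}$. Since $X$ is symmetric, semipolar sets are polar.

\begin{assumption}\label{asn}
The measure $\mu$ is a probability measure, $U\nu\le U\mu$, and $\nu$ charges no polar set. On an open set $O$, the measure $\nu$ has a continuous and strictly positive density, also denoted by $\nu$.
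\end{assumption}

\begin{theorem}[{\cite[Theorem 3.6, Corollary 3.7]{GOZ}}]\label{thm:GOZ}
Let
\begin{equation}\label{eq:f}
f(t,x)=\sup_{S\le t}\E^x\big[U\mu(X_S)\ind_{\{S=t\}}+U\nu(X_S)\ind_{\{S<t\}}\big],
\end{equation}
the supremum being over stopping times. Then $f$ is non-increasing in $t$ and excessive for the process $s\mapsto(t-s,X_s)$. Let $\cR=\{(t,x):f(t,x)=U\nu(x)\}$ and $T=\inf\{t>0:(t,X_t)\in\cR\}$. Under $\P^\mu$, the law of $X_T$ on $\{T<\infty\}$ is $\nu$, and $f(t,\cdot)$ is the potential of the law of $X_{t\wedge T}$.
\end{theorem}

The \emph{barrier function} is $r(x)=\inf\{t\ge0:(t,x)\in\cR\}$. Since $f(t,\cdot)\uparrow U\mu$ as $t\downarrow0$,
\[
O_+:=\{x\in O:r(x)>0\}=\{x\in O:U\mu(x)>U\nu(x)\}.
\]
This set is open, because $U\nu$ is continuous on $O$.

Let $\eta_t\le Ct^{-d/\alpha}$ be the density of $X_t$ on $\{T>t\}$, and let $\nu_t$ be the law of $X_T$ on $\{T\le t\}$. By the strong Markov property,
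\begin{equation}\label{eq:w}
w(t,\cdot):=f(t,\cdot)-U\nu=U(\eta_t+\nu_t-\nu)=\int_t^\infty\eta_s\dd s\qquad\text{a.e.}
\end{equation}
We use the first expression as the pointwise definition on $O$, and the last one off $O$. Put $D=\{(t,x)\in(0,\infty)\times O:w(t,x)>0\}$.

\paragraph{Space-time notation.}
We write $z=(t,x)$, $e_0=(1,0)$ and $Q_\rho(z)=(t-\rho^\alpha,t+\rho^\alpha)\times B_\rho(x)$. Second differences are denoted by $\Delta_\xi v=v(\cdot+\xi)+v(\cdot-\xi)-2v$. Under $\P_z$, the process $X$ starts at $x$ and $Z_s=(t-s,X_s)$. The notation $a\lesssim b$ means $a\le Cb$.

\begin{lemma}\label{lem:basic}
Under Assumption~\ref{asn} the following hold.
\begin{enumerate}
\item On $(0,\infty)\times O$, the function $w$ is continuous and locally Lipschitz in $t$. It satisfies $(\partial_t-L)w=m-\nu$ in distributions, where $0\le m\le\nu$ and $m=0$ on $D$.
\item For $z$ in a compact subset of $D$ and small $\theta>0$, we have $w(z)-w(z+\theta e_0)\ge c\theta$.
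\item Let $\varphi(x,y)\ge0$ and its derivatives up to order two be bounded by $A(1+|y|)^{-d-\alpha}$, for $x$ in a ball. Then $\Phi(t,x)=\int\varphi(x,y)w(t,y)\dd y$ is $CA$-Lipschitz, and for $\xi=(\theta,h)$
\[
\Delta_\xi\Phi(t,x)=\E^\mu\big[\varphi(x,X_T)\,(|\theta|-|T-t|)^+\big]+O(A|\xi|^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $t\ge t_1>0$, the laws of $X_{t\wedge T}$ have uniformly bounded densities on compact subsets of $O$. Their potentials are therefore equicontinuous there. The Lipschitz bound and the equation follow from \eqref{eq:w}, with $m(t,\cdot)$ the density of $\nu_t$. The point $(T,X_T)$ lies in the closure of $\cR$. Hence $w(t,X_T)=0$ if $T\le t$ and $X_T\in O$, and we can take $m=0$ on $D$.

(2) Let $(t,x)\in D$. Then $\P^\mu(T>t)>0$, and $[0,t+\delta]\times B_\delta(x)$ misses $\cR$ for small $\delta$. With positive probability $X$ jumps into $B_{\delta/2}(x)$ before time $T\wedge(t/2)$. By (A3) in $B_\delta(x)$, we get $\eta\ge c$ a.e.\ near $(t,x)$.

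(3) Since $w\le U\mu$, the integral $\int w(t,y)(1+|y|)^{-d-\alpha}\dd y$ is bounded. Thus $\nabla\Phi$, $\nabla^2\Phi$, $\partial_t\Phi$ and $\partial_t\nabla\Phi$ are $O(A)$, and it suffices to treat $h=0$. We have
\[
\partial_t\Phi=\E^\mu[\varphi(x,X_T);T\le t]-\E^\mu[\varphi(x,X_{t\wedge T})],
\]
and the last term is $CA$-Lipschitz in $t$ by Dynkin's formula.
\end{proof}

\section{Regularity of the free boundary}\label{sec:main}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{asn} hold.
\begin{enumerate}
\item\label{it:cont} The function $r$ is finite on $O$ and continuous on $O_+$. If $\varpi(h)\ge h$ is a modulus of continuity of $\nu$ on $O$, then $|r(x)-r(y)|\le C\varpi(|x-y|)$ locally in $O_+$.
\item\label{it:reg} If $\nu\in C^{1,1}_{\rm loc}(O)$, then $r$ is locally semiconvex in $O_+$, and
\[
r\in C^{1,1}_{\rm loc}(O_+)\ \text{ if }0<\alpha<1,\qquad r\in C^{1,1/2}_{\rm loc}(O_+)\ \text{ if }1\le\alpha<2 .
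\]
\item\label{it:sharp} Item \ref{it:reg} is optimal. For $\alpha<1$ there is an example with $\nu\in C^\infty(O)$ and $r\notin C^2(O_+)$. For $\alpha\ge1$ and $\gamma>1/2$ there is an example with $\nu\in C^\infty(O)$ and $r\notin C^{1,\gamma}_{\rm loc}(O_+)$. In both cases $\mu=\delta_0$.
\end{enumerate}
\end{theorem}

The solutions of the nonlocal supercooled Stefan problem constructed in \cite[Theorems 1.1 and 1.3]{CKKN} are the densities $\eta$ of Root embeddings. The freezing time is $r$, the initial liquid region is the open set $E=\{r>0\}$, and $\nu=1$ on $E$ outside a prescribed insulated set $G$, which may be empty. Taking $O=E\setminus\overline G$ gives the following.

\begin{corollary}
For these solutions, the interface over $E\setminus\overline G$ is the graph of a locally semiconvex function. This function is $C^{1,1}_{\rm loc}$ for $\alpha<1$ and $C^{1,1/2}_{\rm loc}$ for $\alpha\ge1$.
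\end{corollary}

\begin{remark}[Critical points]
The interface has infinite speed at the critical points of $r$, but these are not the points that limit its regularity. For $\alpha\ge1$ and $x$ near a critical point, the proof gives
\[
|\nabla r(x+h)-\nabla r(x)|\lesssim|h|+|\nabla r(x)|^{2/\alpha^2}|h|^{1/2}.
\]
\end{remark}

\begin{remark}[Scope]
The theorem is an interior result, and makes no claim on $\partial O_+$. As in \cite{GOZ,CKKN}, we do not treat the recurrent case $d=1\le\alpha$.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We prove items \ref{it:cont} and \ref{it:reg} in three parts.
\begin{description}
\item[Semiconvexity.] A rule that is optimal at $z$ is admissible at $z+\xi$. This bounds second differences of $r$ from below (Section~\ref{ss:semi}).
\item[Flatness.] Estimates on survival in $D$ show that $r$ is differentiable, and flat to order $\alpha$ at its critical points (Sections~\ref{ss:surv} and \ref{ss:flat}).
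\item[Improvement of flatness.] The loss from using that rule at $z+\xi$ is superlinear in the oscillation of $\nabla r$. This bounds second differences from above, and an induction over scales concludes (Sections~\ref{ss:key} and \ref{ss:iter}).
\end{description}
All assertions are local, so we may shrink $O$ and assume that a modulus $\varpi$ exists. If $\nu\in C^{1,1}$ we take $\varpi(h)=Ch$.

\subsection{Continuity and semiconvexity}\label{ss:semi}

Fix $z_0=(t_0,x_0)\in(0,\infty)\times O$. Take a ball $B$ centred at $x_0$, and $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$ and $\chi=1$ on $2B$. Take $Q=Q_{\rho_0}(z_0)$ with closure in $(0,\infty)\times B$. Constants may depend on these choices, and all shifts $\xi,\zeta$ below are small. Put
\[
u=\chi w,\qquad F(t,x)=\int(1-\chi(y))\,w(t,y)J(y-x)\dd y,\qquad g=F-\nu .
\]
Lemma~\ref{lem:basic}(3) applies to $F$, and $(\partial_t-L)u=g+m$ on $(0,\infty)\times B$. For $z\in Q$ and any stopping time $S$ not exceeding the exit time of $Z$ from $Q$,
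\begin{equation}\label{eq:dynkin}
u(z+\xi)=\E_z\Big[u(Z_S+\xi)+\int_0^S(g+m)(Z_s+\xi)\dd s\Big].
\end{equation}
This follows from Dynkin's formula by mollification, since $u$ is continuous, $g+m$ is bounded, and the occupation measure of $Z$ is absolutely continuous. Define
\[
\tau=\inf\{s\ge0:Z_s\notin D\cap Q\},\qquad H(z)=\E_z[\tau].
\]
By (A1),
\begin{equation}\label{eq:exit}
\P_z(Z_\tau\notin Q)\lesssim H(z),\qquad z\in Q_{\rho_0/2}(z_0).
\end{equation}

\begin{lemma}\label{lem:interior}
Locally in $(0,\infty)\times O$ we have $|w(t,x+h)-w(t,x)|\lesssim\varpi(|h|)$. If $\nu\in C^{1,1}$, then also $\Delta_\xi w\ge-C|\xi|^2$.
\end{lemma}

\begin{proof}
For the first claim let $v=u(\cdot+(0,h))-u$ and $a=\varpi(|h|)$. For the second let $v=\Delta_\xi u$ and $a=|\xi|^2$. It suffices to prove $v\ge-Ca$ on $Q_{\rho_0/2}(z_0)$. On $Q\setminus D$ we have $v\ge0$. Since $m\ge0$ vanishes on $D$, \eqref{eq:dynkin} gives $v(z)\ge\E_z[v(Z_S)]-Ca$ for $S\le\tau$.

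Let $\rho_0/2\le\rho<\rho'\le\rho_0$, $z\in Q_\rho(z_0)$ and $\delta=c(\rho'-\rho)^{1\vee1/\alpha}$. Mark each jump $y$ of $X$ independently with probability $q(y/\delta)$, where $q$ is smooth, $q=0$ on $B_{1/2}$ and $q=1$ off $B_1$. Let $S$ be the minimum of $\tau$, the time of the first marked jump, and the exit time from $Q_{(\rho+\rho')/2}(z_0)$.

The first marked jump is independent of the past and has a smooth density $j$. By Lemma~\ref{lem:basic}(3) with $\varphi(x,y)=\chi(y)j(y-x)$, stopping at this jump contributes at least $-Ca\delta^{-d-2}$ to $\E_z[v(Z_S)]$. By scaling, an exit before this jump has probability at most $1/2$ if $c$ is small, and such an exit lands in $Q_{\rho'}(z_0)$. In the remaining case $v(Z_S)\ge0$. So the bounded function $N(\rho)=\sup_{Q_\rho(z_0)}v^-$ satisfies
\[
N(\rho)\le\tfrac12N(\rho')+Ca(\rho'-\rho)^{-C}.
\]
The standard iteration \cite[Lemma 6.1]{Giu} gives $N(\rho_0/2)\lesssim a$.
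\end{proof}

Since $z_0$ was arbitrary, $u=\chi w$ satisfies the same bounds on all of $\R^d$, locally in $t$. We split \eqref{eq:dynkin}, with $S=\tau$, as $w(z+\xi)=I_z(\xi)+\Lambda_z(\xi)$, where
\begin{align*}
I_z(\xi)&=\E_z\Big[u(Z_\tau+\xi)\ind_{\{Z_\tau\notin Q\}}+\int_0^\tau g(Z_s+\xi)\dd s\Big],\\
\Lambda_z(\xi)&=\E_z\Big[u(Z_\tau+\xi)\ind_{\{Z_\tau\in Q\}}+\int_0^\tau m(Z_s+\xi)\dd s\Big].
\end{align*}
We call $\Lambda_z(\xi)\ge0$ the \emph{loss}. It vanishes at $\xi=0$, so $I_z(0)=w(z)$. For $z\in Q_{\rho_0/2}(z_0)$, \eqref{eq:exit} and Lemma~\ref{lem:interior} give
\begin{equation}\label{eq:I}
|I_z(\cdot+(\theta,h))-I_z|\lesssim(|\theta|+\varpi(|h|))H(z),\qquad\Delta_\xi I_z\ge-C|\xi|^2H(z),
\end{equation}
the second bound requiring $\nu\in C^{1,1}$.

\begin{lemma}\label{lem:nondeg}
The function $r$ is finite on $O$. If $t_0=r(x_0)>0$, and $\supp\chi$ and then $Q$ are small enough, then for $z\in Q_{\rho_0/2}(z_0)$ and small $\theta>0$
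\begin{equation}\label{eq:nondeg}
I_z(\xi+\theta e_0)\le I_z(\xi)-c\theta H(z).
\end{equation}
\end{lemma}

\begin{proof}
As $t\to\infty$, both $u(t,\cdot)$ and $F(t,\cdot)$ tend to zero uniformly. The constant in \eqref{eq:exit} does not depend on $t_0$. So for large $t_0$ we have $w(z_0)=I_{z_0}(0)\le-cH(z_0)\le0$. Thus $r(x_0)<\infty$.

Now let $t_0=r(x_0)>0$. Both $u$ and $g$ are non-increasing in time. Suppose first that $\P^\mu(T>t_0)>0$. If $\supp\chi$ is small, then for $t$ near $t_0$ the bounded density $\eta_t$ gives mass at least $c$ to a fixed bounded set off $\supp\chi$. Hence $\partial_tF\le-c$ near $z_0$, and \eqref{eq:nondeg} follows.

Otherwise $F(t_0,\cdot)=0$, so $g\le-c$ on a small $Q$. From $I_z(0)\ge0$ and \eqref{eq:exit},
\[
cH(z)\le\E_z[u(Z_\tau)]\le C\eps H(z)+C\,\P_z(u(Z_\tau)\ge\eps).
\]
For small $\eps$ the last probability is therefore at least $c'H(z)$. On that event $Z_\tau$ lies outside $Q$ and in a fixed compact subset of $D\cap\{\chi>0\}$. Lemma~\ref{lem:basic}(2) now gives \eqref{eq:nondeg}.
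\end{proof}

\begin{proof}[Proof of item \ref{it:cont} and of semiconvexity]
Let $t_0=r(x_0)>0$, and let $\theta=C\varpi(|h|)$ with $C$ large. By \eqref{eq:I} and \eqref{eq:nondeg}, $w(z-(\theta,h))\ge w(z)$ near $z_0$. Hence $r(x+h)\le r(x)+C\varpi(|h|)$ whenever $(r(x),x)$ is near $z_0$. Since $r$ is lower semicontinuous, the case $x=x_0$ shows that $r$ is continuous at $x_0$. The inequality then holds for all $x$ near $x_0$.

If $\nu\in C^{1,1}$ and $\theta=C|\xi|^2$, we get in the same way
\[
w(z+\xi-\theta e_0)+w(z-\xi-\theta e_0)\ge2w(z).
\]
Choose $z$ and $\xi$ so that the two points on the left are $(r(x\pm h),x\pm h)$. Then $|\xi|\lesssim|h|$ and $w(z)=0$, that is, $2r(x)\le r(x+h)+r(x-h)+C|h|^2$.
\end{proof}

From now on $\nu\in C^{1,1}$ and $t_0=r(x_0)>0$. Shrink $B$ and $Q$ so that $r$ is Lipschitz and $r+K|\cdot|^2$ is convex on $B$. Write $\partial r$ for the subdifferential, and $\gap(z)=r(x)-t$. The inequality $w(z+\xi)\ge I_z(\xi)$, together with \eqref{eq:I} and \eqref{eq:nondeg}, gives for $z\in D$ near $z_0$
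\begin{equation}\label{eq:wH}
\int_t^{r(x)}H(s,x)\dd s\lesssim w(z)\lesssim\gap(z)H(z).
\end{equation}
At points of differentiability it also gives
\begin{equation}\label{eq:dwH}
H\lesssim-\partial_tw\le|\nabla_{t,x}w|\lesssim H .
\end{equation}

\subsection{Survival estimates}\label{ss:surv}

Let $z=(t,x)\in D$ be near $z_0$, let $p\in\partial r(x)$, and let $e=p/|p|$ if $p\ne0$. Define
\[
V_z(s)=\frac{\E_z[\tau\wedge s]}{H(z)},\qquad
\ell=\begin{cases}0,&\alpha<1,\\|p|^{4/\alpha^2},&\alpha\ge1,\end{cases}\qquad
\overline V(s)=s+\sqrt{\ell^\alpha s}.
\]
The function $V_z$ is concave, and $V_z(s)\gtrsim s$ for $s\le1$ since $\tau$ is bounded. The constants below do not depend on $z$ or $p$.

\begin{lemma}\label{lem:surv}
There are $s_0,c_0>0$ such that the following hold.
\begin{enumerate}
\item If $\alpha<1$, then $\P_z(\tau>s_0)\ge1/2$.
\item Let $\alpha\ge1$ and $\rho\le R\le c_0|p|$. On $B_{R/2}(x+Re)$, the density of $X_{R^\alpha}$ on $\{\tau>R^\alpha\}$ is at least $cR^{-d}(\rho R)^{-\alpha/2}\,\E_z[\tau\wedge\rho^\alpha]$. In particular, $V_z(\rho^\alpha)\lesssim(\rho/R)^{\alpha/2}V_z(R^\alpha)$.
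\item For every $\alpha$, $V_z\lesssim\overline V$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $Y=X-x$ we have, as long as $X$ is in $B$,
\begin{equation}\label{eq:gap}
\gap(Z_s)>s+p\cdot Y_s-K|Y_s|^2 .
\end{equation}

(1) By (A1), the bound $|Y_s|\le cs$ fails for some $s\le s_0$ with probability at most $C\sum s^{1-\alpha}$, the sum being over dyadic $s\le2s_0$. This is small if $s_0$ is small.

(2) By concavity we may assume $\rho\le R/4$. For small $c_0$, the right side of \eqref{eq:gap} is positive while $X$ is in $B_R(x+Re)$. By (A1) and (A2), with probability at least $c\rho^{-\alpha}\E_z[\tau\wedge\rho^\alpha]$ the process leaves $Q_\rho(z)$ before $\tau$ by a jump into $B_\rho(x+3\rho e)$. Now apply (A3) in $B_R(x+Re)$.

(3) For $\alpha<1$ use (1). For $\alpha\ge1$ and $|p|\ge p_0$, use (2) with $R=c_0p_0$. It remains to treat $|p|<p_0$, with $p_0$ small. Then $\ell\le c_0|p|$ and $\ell^2$ is much smaller than $\lambda:=\ell^\alpha=|p|^{4/\alpha}$. Suppose that $\tau>\lambda$ and $Y_\lambda\in B_{\ell/2}(\ell e)$. By \eqref{eq:gap}, we have $\tau>s_0$ provided that
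\[
|Y_s-Y_\lambda|\le c\min(s/|p|,\sqrt s)\qquad\text{for }\lambda\le s\le s_0 .
\]
Summing (A1) over dyadic $s\in[\lambda,2s_0]$, this fails with probability at most
\begin{equation}\label{eq:union}
C\sum_s\big(|p|^\alpha s^{1-\alpha}+s^{1-\alpha/2}\big)\lesssim|p|^{(2-\alpha)^2/\alpha}\log\frac1{|p|}+s_0^{1-\alpha/2}.
\end{equation}
This is less than $1/2$ for small $p_0$ and $s_0$. So (2) with $R=\ell$ gives $H(z)\gtrsim(\lambda s)^{-1/2}\E_z[\tau\wedge s]$ for $s\le\lambda$. Concavity then gives $V_z(s)\lesssim s$ for $s\ge\lambda$. If $p=0$, the same union bound shows directly that $H(z)\gtrsim1$.
\end{proof}

We shall use the elementary rearrangement inequality
\begin{equation}\label{eq:rearr}
0\le\Psi\le A,\quad\int\Psi\le A\eps\qquad\Longrightarrow\qquad\E\int_0^S\Psi(s)\dd s\le A\,\E[S\wedge\eps].
\end{equation}

\begin{lemma}\label{lem:upper}
Let $Q_\rho(z)\subset Q$. Let $\psi\ge0$ be bounded and measurable, and vanish on $Q_\rho(z)\setminus D$. Assume $\psi(z')=\E_{z'}[\psi(Z_{S\wedge\tau})]$ for all $z'\in Q_\rho(z)$ and all $S$ not exceeding the exit time from $Q_\rho(z)$. Put
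\[
\Psi(s)=\int\frac{\psi(t-s,x+y)}{(\rho+|y|)^{d+\alpha}}\dd y,\qquad0\le s\le\rho^\alpha .
\]
If $\Psi\le A$ and $\int\Psi\le A\eps$, then $\psi(z)\lesssim A\,\E_z[\tau\wedge\rho^\alpha\wedge\eps]$. One can always take $\eps=\rho^\alpha$.
\end{lemma}

\begin{proof}
By scaling let $\rho=1$. Let $z'=(t',x')\in Q_{1/2}(z)$ with $t'\le t$. Let $S$ be the minimum of $a$ and the exit time of $X$ from $B_b(x')$, where $a\in[c,2c]$, $2c=1-2^{-\alpha}$ and $b\in[1/8,1/4]$. Since $\psi(Z_\tau)=0$ on $\{\tau<S\}$, we have $\psi(z')\le\E_{z'}[\psi(Z_S)]$.

By (A2) and (A3), the exit time and the exit position $x'+y$ have joint density at most $C(1+|y|)^{-d-\alpha}(1+(|y|-b)^{-\alpha/2})$, for $|y|>b$. The density of $X_a$ is bounded. Averaging over $a$ and $b$ gives $\psi(z')\lesssim\int\Psi$.

Now start from $z$ and stop on leaving $Q_{1/4}(z)$. Use (A1) for exits into $Q_{1/2}(z)$ and (A2) for the other exits. This gives
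\[
\psi(z)\lesssim\E_z\int_0^{\tau\wedge1}\Big(\Psi(s)+\int\Psi\Big)\dd s ,
\]
and \eqref{eq:rearr} applies to both summands.
\end{proof}

\subsection{Flatness}\label{ss:flat}

In this subsection $\alpha\ge1$.

\begin{lemma}\label{lem:diff}
The function $r$ is differentiable at $x_0$.
\end{lemma}

\begin{proof}
We may assume that $\partial r(x_0)$ contains some $p=|p|e\neq0$. For small $\rho$, let $\langle\cdot\rangle$ denote the average over
\[
\Gamma=[t_0-3\rho^\alpha,t_0-2\rho^\alpha]\times B_\rho(x_0+3\rho e).
\]
We have $r>t_0$ on a fixed ball $B_c(x_0+ce)$. So (A3) gives $H\gtrsim\rho^{\alpha/2}$ on $\Gamma$, and $A_\rho:=\rho^{-\alpha}\langle H\rangle\to\infty$ as $\rho\to0$. Below, $z\in D$ is so close to $z_0$, depending on $\rho$, that $r>t$ on $B_{2\rho}(x_0+3\rho e)$ and $z\in Q_{\rho/4}(z_0)$.

\emph{Step 1: an upper bound.} We claim that
\begin{equation}\label{eq:carleson}
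H(z)\lesssim A_\rho\,\E_z[\tau\wedge\rho^\alpha].
\end{equation}
Let $\tau_\rho$ be the minimum of $\tau$ and the exit time from $Q_\rho(z)$. Lemma~\ref{lem:upper}, applied to $\E_\cdot[H(Z_{\tau_\rho})]\le H$, gives $H(z)\lesssim(1+\sup\Psi)\E_z[\tau\wedge\rho^\alpha]$, where $\Psi$ is formed with $H$.

To bound $\Psi$, start from $z'\in\Gamma$ and mark jumps $y$ with intensity $c(\rho+|y|)^{-d-\alpha}\le J(y)$. With probability at least $c$, the first marked jump occurs while $Z$ is still in $Q_\rho(z')$. Moreover $H(t_1,\cdot)\gtrsim H(t_2,\cdot)$ for $t_1\le t_2$ near $t_0$, because $D$ is a subgraph. The Markov property at that jump gives $H(z')\gtrsim\rho^\alpha\sup\Psi$. This proves \eqref{eq:carleson}.

\emph{Step 2: a lower bound.} Let $v=\partial_\zeta u$, with $\zeta$ bounded, and suppose that $v\ge0$ a.e.\ on $Q_R(z_0)\subset Q$. We claim that for $\rho$ small compared with $R$, and if $u$ is differentiable at $z$,
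\begin{equation}\label{eq:lower}
v(z)\ge\big(c\rho^{-\alpha}\langle v\rangle-C_R\big)\,\E_z[\tau\wedge\rho^\alpha].
\end{equation}
Let $S$ be the minimum of $\tau$, the exit time from $Q_R(z_0)$, and an independent uniform time in $[\rho^\alpha,4\rho^\alpha]$. By \eqref{eq:dynkin}, the function
\[
\xi\mapsto\E_z\Big[u(Z_S+\xi)\ind_{\{Z_S\notin Q\setminus D\}}+\int_0^Sg(Z_s+\xi)\dd s\Big]
\]
touches $u(z+\xi)$ from below at $\xi=0$. Off $Q\setminus D$ the law of $Z_S$ is absolutely continuous. We may thus differentiate, and obtain $v(z)=\E_z[v(Z_S);Z_S\notin Q\setminus D]+O(\E_z[S])$. By (A1), $\P_z(Z_S\notin Q_R(z_0))\le C_R\E_z[S]$. As in Lemma~\ref{lem:surv}(2), the law of $Z_S$ dominates $c\rho^{-\alpha}\E_z[\tau\wedge\rho^\alpha]$ times the uniform law on $\Gamma$. This proves \eqref{eq:lower}.

\emph{Step 3: conclusion.} Write $\eta=-\partial_tw$ and fix a coordinate $j$. Let $a\le b$ be the lower and upper limits of $\partial_jw/\eta$ at $z_0$, along points of differentiability in $D$. They are finite by \eqref{eq:dwH}. Suppose $a<b$. Given $\delta\in(0,1)$, choose $R$ so that
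\[
v_1=\partial_jw-(a-\delta)\eta\ge0,\qquad v_2=(b+\delta)\eta-\partial_jw\ge0\qquad\text{a.e.\ on }Q_R(z_0).
\]
One of them satisfies $\langle v_i\rangle\ge\frac12(b-a)\langle\eta\rangle$. For small $\rho$, the bounds \eqref{eq:dwH}, \eqref{eq:carleson} and \eqref{eq:lower} give $v_i\ge c(b-a)\eta$ near $z_0$, with $c$ independent of $\delta$. By the definition of $a$ and $b$ this forces $\delta\ge c(b-a)$, which is false for small $\delta$.

So $a=b$. For every $\delta>0$, the function $w$ is then non-increasing near $z_0$ in the directions $(\pm a+\delta,\pm e_j)$. Hence $\partial_jr(x_0)$ exists and equals $a$. A semiconvex function is differentiable wherever its partial derivatives exist.
\end{proof}

\begin{lemma}\label{lem:crit}
If $\nabla r(x_0)=0$, then $r(x_0+y)-t_0=o(|y|^\alpha)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:dynkin} at $(t_0+s,x_0)$, where $u=0$, and stop at time $s$ or on leaving $Q$. Divide by $s$ and let $s\to0$. By (A3) and Fatou's lemma,
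\begin{equation}\label{eq:int}
\int_{|y|<\rho_0/2}w(t_0,x_0+y)\,|y|^{-d-\alpha}\dd y<\infty .
\end{equation}
We know that $r(x_0+y)-t_0\ge-K|y|^2$. Suppose that for some $\delta\in(0,1)$ and arbitrarily small $\rho$ there is $|y|=\rho$ with $r(x_0+y)\ge t_0+2\delta\rho^\alpha$. By semiconvexity, $r\ge t_0+\delta\rho^\alpha$ on some ball $B_\rho(x_1)\subset B_{3\rho}(x_0)$.

Start $Z$ in $[t_0,t_0+\delta\rho^\alpha)\times B_{\rho/2}(x_1)$. With probability at least $c$, the process $X$ stays in $B_\rho(x_1)$ for a time $2\rho^\alpha$. The time coordinate is then below $t_0-\rho^\alpha$. By the union bound \eqref{eq:union} with $p=0$, the process survives for a further fixed time with probability at least $1/2$. So $H\ge c$ at these starting points, and \eqref{eq:wH} gives $w(t_0,\cdot)\gtrsim\delta\rho^\alpha$ on $B_{\rho/2}(x_1)$. The part of \eqref{eq:int} over $|y|<3\rho$ is therefore at least $c\delta$, a contradiction.
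\end{proof}

\subsection{The loss estimate}\label{ss:key}

For $x$ near $x_0$ define
\[
\omega(\rho)=\omega_x(\rho)=\rho+\diam\partial r\big(\overline{B_\rho(x)}\cap B\big).
\]
Sums over $\rho$ run over dyadic $\rho<\rho_1$, where $\rho_1$ is a fixed small dyadic number.

\begin{proposition}\label{prop:key}
There is $K_1\ge4$ such that the following holds for $x$ near $x_0$, $p\in\partial r(x)$ and small $h>0$. Write $R=\rho\vee h$ and $\eps_\rho=(\rho\wedge h)\,\omega(4R)$. Then
\begin{equation}\label{eq:key}
h\,\omega(h)\lesssim h\overline V(h)+\sum_\rho E_\rho .
\end{equation}
For each $\rho$ we may take
\begin{equation}\label{eq:ET}
E_\rho=\eps_\rho\,\rho^{-\alpha}\,\overline V(\eps_\rho\wedge\rho^\alpha).
\end{equation}
If $\alpha\ge1$ and $\omega(K_1R)\le|p|/4$, we may instead take
\begin{equation}\label{eq:ES}
E_\rho=\Big(\frac{\eps_\rho}{|p|\rho}\Big)^2\,(|p|\rho+\rho^\alpha)\,\Big(\frac R\rho\Big)^{\alpha/2}.
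\end{equation}
\end{proposition}

We first compare the loss with second differences of $u$ in a direction transversal to the free boundary. For a cylinder $Q'\subset Q$, let $\Lambda^{Q'}(z')$ be the loss $\Lambda_{z'}(\xi)$ defined with $Q'$ in place of $Q$. It vanishes off $Q'$.

\begin{lemma}\label{lem:compare}
Suppose that $(Q'\cap D)+\xi+\zeta\subset D$ and that $(Q'\setminus D)+\xi-\zeta$ misses $D$. Then
\[
0\le\Lambda^{Q'}\le v:=(\Delta_{4\zeta}u+\Delta_\zeta u)(\cdot+\xi+\zeta)+C|\zeta|^2 .
\]
\end{lemma}

\begin{proof}
By semiconvexity, $v\ge0$ for large $C$. For $z'\in Q'\setminus D$ put $\phi(j)=u(z'+\xi+j\zeta)\ge0$. Since $\phi(-1)=0$, we have $\phi(5)\ge3\phi(1)$ and $\phi(1)\ge\phi(0)$, up to errors $O(|\zeta|^2)$. Thus $\phi(5)-2\phi(1)+\phi(-3)\ge\phi(0)-C|\zeta|^2$. For large $C$ this gives $v\ge u(\cdot+\xi)$ on $Q'\setminus D$.

On $Q'\cap D$ we have $m(\cdot+\xi+\zeta)=0$. So the integrand in \eqref{eq:dynkin} for $v$ is at least $m(\cdot+\xi)-C|\zeta|^2$ there. Apply \eqref{eq:dynkin} up to the exit time from $Q'\cap D$, and enlarge $C$.
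\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $|y_0|\le2h$ and $2\theta=r(x+y_0)+r(x-y_0)-2r(x)$. It suffices to bound $\theta$ by the right side of \eqref{eq:key}. Indeed, the non-negative convex function $r(x+y)-r(x)-p\cdot y+K|y|^2$ then obeys the same bound on $B_{2h}$, and this controls its subgradients on $\overline{B_h}$.

We may assume $\theta>0$. Put
\[
\xi_\pm=(r(x\pm y_0)-r(x),\pm y_0)=\theta e_0\pm\xi_0,\qquad|\xi_0|\lesssim h .
\]
Let $z=(t,x)$ with $t<r(x)$. Since $w\ge0$, we have $I_z(\xi_\pm)\ge-\Lambda_z(\xi_\pm)$. So \eqref{eq:nondeg} gives
\begin{equation}\label{eq:master}
2c\theta H(z)\le2w(z)+\Delta_{\xi_0}I_z(0)+\Lambda_z(\xi_+)+\Lambda_z(\xi_-).
\end{equation}
We divide by $H(z)$ and let $t\uparrow r(x)$. The term $w(z)/H(z)$ tends to zero by \eqref{eq:wH}. We bound the other terms uniformly in $t$.

\emph{Step 1: the second difference of $I_z$.} By Lemma~\ref{lem:basic}(3),
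\[
\Delta_{\xi_0}g(Z_s)\lesssim h^2+\E^\mu\big[(Ch-|T-t+s|)^+\big].
\]
The last term is $O(h)$, and its integral in $s$ is $O(h^2)$. By \eqref{eq:rearr}, the running part of $\Delta_{\xi_0}I_z(0)$ is at most $Ch\,\E_z[\tau\wedge h]$.

The terminal part is at most $\psi(z)$, where $\psi=\E_\cdot[\Delta_{\xi_0}u(Z_\tau)+Ch^2;Z_\tau\notin Q]\ge0$. By \eqref{eq:dynkin}, $\psi\le\Delta_{\xi_0}u+C'h^2$. Apply Lemma~\ref{lem:upper} at radius $\rho_1$. Since $u$ is Lipschitz, $\Psi\lesssim h$. Moving one difference onto the weight, which has bounded variation in space-time, gives $\int\Psi\lesssim h^2$. Altogether, by Lemma~\ref{lem:surv}(3),
\[
\Delta_{\xi_0}I_z(0)\lesssim h\,\E_z[\tau\wedge h]\lesssim h\overline V(h)H(z).
\]

\emph{Step 2: decomposition of the loss.} Let $\xi=\xi_+$; the other sign is identical. Write $\Lambda^\rho=\Lambda^{Q_\rho(z)}$ and $\psi_\rho=\Lambda^{2\rho}-\Lambda^\rho$. With $\tau_\rho$ the exit time from $D\cap Q_\rho(z)$, the strong Markov property gives
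\[
\psi_\rho=\E_\cdot\big[\Lambda^{2\rho}(Z_{\tau_\rho});Z_{\tau_\rho}\notin Q_\rho(z)\big].
\]
So $0\le\psi_\rho\le\Lambda^{2\rho}$, and Lemma~\ref{lem:upper} applies to $\psi_\rho$. Since $z\in D$, we have $\Lambda^\rho(z)\to0$ as $\rho\to0$. Hence
\[
\Lambda_z(\xi)=(\Lambda^Q-\Lambda^{\rho_1})(z)+\sum_\rho\psi_\rho(z).
\]
For $z'=(t',x+y)$ with $|y|\le2\rho$,
\begin{equation}\label{eq:shift}
|\gap(z'+\xi)-\gap(z')|=|r(x+y+y_0)-r(x+y)-r(x+y_0)+r(x)|\le2\eps_\rho .
\end{equation}

\emph{Step 3: shifts in time.} By \eqref{eq:shift}, Lemma~\ref{lem:compare} applies on $Q_{2\rho}(z)$ with $\zeta=-2\eps_\rho e_0$. Since $u$ is Lipschitz in time, $v\lesssim\eps_\rho$, and the integral of $v$ over a time interval is $O(\eps_\rho^2)$. Lemma~\ref{lem:upper} gives
\[
\psi_\rho(z)\lesssim\eps_\rho\rho^{-\alpha}\,\E_z[\tau\wedge\rho^\alpha\wedge\eps_\rho].
\]
By Lemma~\ref{lem:surv}(3), this is at most $CE_\rho H(z)$ with $E_\rho$ as in \eqref{eq:ET}. The same argument on $Q$, with $\zeta=-Che_0$, gives $(\Lambda^Q-\Lambda^{\rho_1})(z)\lesssim h\overline V(h)H(z)$.

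\emph{Step 4: shifts in space.} Let $\alpha\ge1$ and $\omega(K_1R)\le|p|/4$. Then $|\nabla r-p|\le|p|/4$ on $B_{K_1R}(x)\cap B$, and $R\le|p|/(4K_1)$. We may assume $\gap(z)\lesssim|p|\rho+\rho^\alpha$. Otherwise $Q_{2\rho}(z)$ and $Q_{2\rho}(z)+\xi$ both lie in $D$, and $\psi_\rho=0$.

By \eqref{eq:shift}, Lemma~\ref{lem:compare} applies with $\zeta=(0,4\eps_\rho e/|p|)$, and $|\zeta|\le\rho$. Integrate $v\ge0$ against a smooth bump that equals $1$ on $B_{2\rho}(x)$ and is supported in $B_{4\rho}(x)$. Moving the second differences onto the bump and using Lemma~\ref{lem:upper}, we get
\begin{equation}\label{eq:space}
\frac{\psi_\rho(z)}{H(z)}\lesssim\frac{|\zeta|^2}{\rho^2}\,(W+\rho^2)\,\frac{V_z(\rho^\alpha)}{\rho^\alpha}.
\end{equation}
Here $W$ is the supremum of $w(z')$ over $|x'-x|\le11R$ and $\gap(z')\le C_1(|p|\rho+\rho^\alpha)$, and $C_1$ is an absolute constant.

Put $G=|p|R+R^\alpha$ and $A=R^\alpha/V_z(R^\alpha)$. Lemma~\ref{lem:surv}(3) and $\ell\lesssim|p|$ give $A\gtrsim R/|p|\gtrsim G$. We claim that
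\begin{equation}\label{eq:W}
W+\rho^2\lesssim(|p|\rho+\rho^\alpha)A .
\end{equation}
Let $z_1=(t_1,x_1)$ satisfy $|x_1-x|\le11R$ and $\gap(z_1)=C_1G$. For a large constant $N$, let $z_2=(t-(NR)^\alpha,x_2)$ with $x_2\in B_R(x+NRe)$. We choose $K_1$ large in terms of $N$ and $c_0$. The point $z_3=2z_1-z_2$ satisfies
\[
t_3\ge r(x)-CG+NR^\alpha,\qquad r(x_3)\le r(x)-N|p|R/2,
\]
with $C$ independent of $N$. So $w(z_3)=0$ for large $N$. Semiconvexity and \eqref{eq:wH} give
\[
2w(z_1)\le w(z_2)+CR^2\lesssim G\,H(z_2)+GA .
\]
By Lemma~\ref{lem:surv}(2) at radius $NR$ and the Markov property, the average of $H(z_2)$ over $x_2$ is at most $CA$. Hence $w(z_1)\lesssim GA$. By semiconvexity in time, $w(z')\lesssim\gap(z')A$ on the segment from $z_1$ to $(r(x_1),x_1)$. Since also $\rho^2\le|p|\rho\cdot R/|p|$, this proves \eqref{eq:W}.

Finally, Lemma~\ref{lem:surv}(2) gives $A\,V_z(\rho^\alpha)\rho^{-\alpha}\lesssim(R/\rho)^{\alpha/2}$. With \eqref{eq:space} and \eqref{eq:W}, this yields \eqref{eq:ES}.
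\end{proof}

\subsection{Iteration}\label{ss:iter}

To prove item \ref{it:reg}, we show that $\omega_x(h)\lesssim h$ for $\alpha<1$ and $\omega_x(h)\lesssim\sqrt h$ for $\alpha\ge1$, uniformly for $x$ near $x_0$. It is enough to consider dyadic $h$.

\paragraph{The case $\alpha<1$.}
By \eqref{eq:ET}, $E_\rho\le\eps_\rho^2\rho^{-\alpha}$. The terms with $\rho<h$ form a geometric series, so
\[
\omega(h)\lesssim h+h\sum_{\rho\ge h}\omega(4\rho)^2\rho^{-\alpha}.
\]
Suppose $\omega(\rho)\lesssim\rho^\gamma$, which holds for $\gamma=0$. If $2\gamma\le\alpha$, then $\omega(h)\lesssim h^{1+2\gamma-\alpha}\log(1/h)$, so $\gamma$ can be increased by $(1-\alpha)/2$. After finitely many steps $2\gamma>\alpha$, and then $\omega(h)\lesssim h$.

\paragraph{The case $\alpha\ge1$ and $\nabla r(x_0)\ne0$.}
Here $|p|$ is bounded below near $x_0$. Let $\delta>0$ be small. By Lemma~\ref{lem:diff} and upper semicontinuity of $\partial r$, there is $\rho_2$ with $\omega_x(K_1\rho_2)\le\delta$ for all $x\in B_{\rho_2}(x_0)$. For $h\le\rho_2$, use \eqref{eq:ES} when $\rho\le\rho_2$ and \eqref{eq:ET} otherwise. This gives
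\[
\omega(h)\le C_\delta\sqrt h+C\delta\sum_{h\le\rho\le\rho_2}\frac h\rho\,\omega(4\rho),
\]
with $C$ independent of $\delta$. If $\omega(\rho)\le M\sqrt\rho$ for dyadic $\rho>h$, then $\omega(h)\le(C_\delta+C'\delta M)\sqrt h$. For $\delta$ small and $M$ large, downward induction gives $\omega(h)\le M\sqrt h$.

\paragraph{The case $\alpha\ge1$ and $\nabla r(x_0)=0$.}
Lemma~\ref{lem:crit} and semiconvexity give $\omega_{x_0}(\rho)=o(\rho^{\alpha-1})$. We choose parameters in the following order. First take $\delta>0$ small. Next take $\rho_3$ with $\omega_{x_0}(\rho)\le\delta\rho^{\alpha-1}$ for $\rho\le8\rho_3$. Then take a dyadic $\rho_2<\rho_3$ so small that $M=\delta\rho_2^{\alpha-2}$ is large. Finally take $x\in B_{\rho_2}(x_0)$ so close to $x_0$ that $|p|$ is small; in particular $\ell\le\rho_2$. The implicit constants below do not depend on these choices. We claim that
\begin{equation}\label{eq:claim}
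\omega(h)\le2M\phi(h),\qquad\phi(h)=h+\sqrt{\ell h}.
\end{equation}
For $h\ge\rho_2$ this follows from $\omega_x(h)\le\omega_{x_0}(2h)$. Let $h<\rho_2$, and assume \eqref{eq:claim} at all larger dyadic scales. Put $b_\rho=\omega(4\rho)\rho^{1-\alpha}$. We split the sum in \eqref{eq:key} into the following ranges.

\emph{(a) $\rho\ge h\vee\ell$.} By \eqref{eq:ET} and $\ell\le\rho$,
\[
E_\rho\le\rho^{-\alpha}\big(\eps_\rho^2+\eps_\rho^{3/2}\ell^{\alpha/2}\big)\le h\phi(h)\,\frac{\omega(4\rho)}\rho\,\big(b_\rho+\sqrt{b_\rho}\big).
\]
For $\rho\le\rho_2$ we have $\omega(4\rho)/\rho\lesssim M$ and $b_\rho\lesssim\delta(\rho/\rho_2)^{2-\alpha}$. For $\rho_2<\rho\le\rho_3$ we have $\omega(4\rho)/\rho\lesssim M(\rho_2/\rho)^{2-\alpha}$ and $b_\rho\lesssim\delta$. The scales above $\rho_3$ contribute at most $C_\delta h\phi(h)$, where $C_\delta$ does not depend on $\rho_2$. The total is at most $(CM\sqrt\delta+C_\delta)h\phi(h)$.

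\emph{(b) $\rho<h$, when $\ell\le h$.} For $s\le h^\alpha$ we have $\overline V(s)\le2h^{\alpha/2}\sqrt s$. Let $\beta=(2-\alpha)/4$. Using $(\eps_\rho\wedge\rho^\alpha)^{1/2}\le\eps_\rho^\beta\rho^{\alpha(1/2-\beta)}$ in \eqref{eq:ET}, we get
\[
E_\rho\le2h\,\omega(4h)\,b_h^\beta\,(\rho/h)^{\beta(3-\alpha)}.
\]
The total is at most $CM\delta^\beta h^2$.

\emph{(c) $\rho<\ell$, when $h<\ell$.} Since $4/\alpha^2>1$, we have $\omega(K_1\ell)\le CM\ell\le|p|/4$ for small $|p|$. So \eqref{eq:ES} is available. By induction, $\omega(4R)^2\lesssim M^2\ell R$. Each term with $h\le\rho<\ell$, and also the sum of all terms with $\rho<h$, is thus at most $CM^2\kappa h^2$, where
\[
\kappa=\frac\ell{|p|}+\frac{\ell^\alpha}{|p|^2}=|p|^{4/\alpha^2-1}+|p|^{4/\alpha-2}.
\]
There are $O(\sqrt{\ell/h})$ scales between $h$ and $\ell$. The total is at most $CM^2\kappa\,h\phi(h)$.

Since $\overline V(h)\le\phi(h)$, Proposition~\ref{prop:key} now gives
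\[
\omega(h)\le C\big(1+C_\delta+M\delta^\beta+M^2\kappa\big)\phi(h).
\]
As $\kappa\to0$ when $p\to0$, our order of choices makes the right side at most $2M\phi(h)$. This proves \eqref{eq:claim}, and with it item \ref{it:reg}. \qed

\section{Examples}\label{sec:ex}

We prove item \ref{it:sharp} by constructing two targets, both smooth near a point $x_0$. Their barriers agree on one side of a level set through $x_0$ and separate quickly on the other side. At least one of the two barriers then has limited regularity.

\subsection{A pair of targets}

Let $\mu=\delta_0$ and $\nu=\frac12(p_{1/n}+p_1)$ with $n\ge2$. This density is smooth and at least $c(1+|x|)^{-d-\alpha}$, and $O=O_+=\R^d$. By item \ref{it:reg}, $r\in C^1(\R^d)$. It is not constant, because $\nu$ is not of the form $p_t$. Fix $x_0$ with $p=\nabla r(x_0)\ne0$, and put $t_0=r(x_0)$.

For $\alpha=1$ we can make $|p|$ as large as we like by varying $n$ and $x_0$. Otherwise the barriers $r_n$ would be uniformly Lipschitz, and there are two cases. If $r_n(0)\to0$ along a subsequence, then $T\to0$ along it, by scaling and Blumenthal's zero--one law. If not, $r_n\ge c$ near $0$. Then $\nu(B_\delta(0))$ is at most the probability of visiting $B_\delta(0)$ after time $c$, which tends to $0$ with $\delta$. Both cases contradict $\nu\to\frac12(\delta_0+p_1)$.

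Let $W=w(t_0,\cdot)$. Choose $a\in\{W>0\}$ and a cutoff $\chi_1\in C_c^\infty(\{W>0\})$ that equals $1$ near $a$. For small $\eps>0$ put
\[
\psi=\min\big(W,\ \eps\chi_1k(\cdot-a)\big),\qquad\widetilde\nu=\nu-L\psi .
\]
The function $\psi$ is continuous, vanishes near $x_0$, and equals $W$ on a closed ball $A$ around $a$.

\begin{lemma}\label{lem:pair}
The pair $(\mu,\widetilde\nu)$ satisfies Assumption~\ref{asn} on a neighbourhood of $x_0$, where $\widetilde\nu$ is smooth. Its value function satisfies $\widetilde f\ge f$, with equality for $t\le t_0$. On $A$ we have $\widetilde f-f\ge c(t-t_0)^+$ for $t$ near $t_0$.
\end{lemma}

\begin{proof}
We show that $L\psi\le\nu':=\nu-\nu_{t_0}$. On the open set $\{W>0\}$ we have $\nu'=\nu$. Also $L(\chi_1k(\cdot-a))\le C(1+|x|)^{-d-\alpha}$. So for small $\eps$, both $U\nu'+\eps\chi_1k(\cdot-a)$ and $U\nu'+W=U\eta_{t_0}$ are superharmonic for $L$ in this set. Hence so is their minimum $U\nu'+\psi$. On the other hand, every surviving path that jumps into $\{W=0\}$ after time $t_0$ is stopped. So (A2) gives $\nu'\ge J*W\ge J*\psi=L\psi$ a.e.\ on $\{W=0\}$.

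Thus $\widetilde\nu\ge0$, and $U\widetilde\nu=U\nu+\psi\le f(t_0,\cdot)\le U\mu$. This potential is bounded, so $\widetilde\nu$ charges no polar set. Near $x_0$, the function $L\psi$ is smooth and $O(\eps)$.

By \eqref{eq:f}, $\widetilde f\ge f$. For $t\le t_0$ the excessive function $f$ dominates the new payoff, so $\widetilde f=f$. On $A$ we have $\widetilde f-f\ge W-w(t,\cdot)$, and Lemma~\ref{lem:basic}(2) applies.
\end{proof}

In particular $\widetilde r=t_0$ on $A$, so the new barrier has a flat piece. Near $x_0$ we have $\widetilde r\ge r$, with equality on $\{r\le t_0\}$.

\subsection{Separation of the barriers}

We use the notation of Section~\ref{sec:proof} for $(\mu,\nu)$ at $z_0=(t_0,x_0)$, with $\supp\chi$ small and disjoint from $\supp\psi$. Let $\vartheta=1/2$ if $\alpha>1$, and $\vartheta=\frac1\pi\arctan|p|$ if $\alpha=1$.

\begin{lemma}\label{lem:Vlower}
Let $\alpha\ge1$ and $1-\vartheta<\gamma<1$. For small $s$, and $z\in D$ near $z_0$ with $\gap(z)\le s$, we have $V_z(s)\gtrsim s^\gamma$.
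\end{lemma}

\begin{proof}
Let $\beta=\alpha(1-\gamma)<\alpha\vartheta$. Put $G=(\gap^+)^\beta$ on $Q$ and $G=1$ off $Q$. For $z'\in D$ near $z_0$, let $\sigma$ be the exit time from $Q_{c\gap(z')}(z')$, with $c$ small. Let $Y_s=p\cdot X_s$ if $\alpha>1$, and $Y_s=s+p\cdot X_s$ if $\alpha=1$, where $X_0=0$. By scaling, continuity of $\nabla r$ and dominated convergence,
\[
\frac{\E_{z'}[G(Z_\sigma)]}{G(z')}\longrightarrow\E\big[((1+Y_{\sigma'})^+)^\beta\big]\qquad\text{as }z'\to z_0,
\]
where $\sigma'$ is the exit time from $Q_c(0)$. The process $Y$ is strictly stable, with $\P(Y_1<0)=\vartheta$. By (A4) and the strict Jensen inequality, the limit is less than $1$.

So $\E_{z'}[G(Z_\sigma)]\le(1-c)G(z')$ on $D\cap Q'$, for a small cylinder $Q'$ around $z_0$. Iterate these steps. Each lasts at most $G(z')$, and by quasi-left-continuity they cannot accumulate inside $D$. The expected exit time from $D\cap Q'$ is therefore at most $CG$. By (A1), $H\lesssim G$ near $z_0$.

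Finally, start from $z$ and stop on leaving $Q_\rho(z)$, where $\rho^\alpha=s$. At an exit point $z'$ we have $H(z')\lesssim(\rho+|x'-x|)^\beta$. So (A1) and (A2) give $H(z)\lesssim\rho^{\beta-\alpha}\E_z[\tau\wedge s]$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, item \ref{it:sharp}]
By Lemma~\ref{lem:pair}, $\widetilde u\ge u$, and near $z_0$
\[
\widetilde g-g=\int(1-\chi(y))(\widetilde f-f)(t,y)J(y-x)\dd y\ge c(t-t_0)^+ .
\]
Let $x=x_0+he$ with $h>0$ small, and $z=(t,x)$ with $t$ just below $r(x)$. Then $t-t_0\ge|p|h/2$. Apply \eqref{eq:dynkin} to $\widetilde u$, with the stopping time $\tau$ of the original problem. By \eqref{eq:I}, for small $\theta\ge0$,
\[
\widetilde w(z+\theta e_0)\ge I_z(\theta e_0)+c\,\E_z\int_0^\tau(t-s-t_0)^+\dd s\ge\big(c\,hV_z(h)-C\theta\big)H(z).
\]
Hence $\widetilde r(x)\ge t+c\,hV_z(h)$. Let $t\uparrow r(x)$, and use Lemma~\ref{lem:Vlower} or the bound $V_z(h)\gtrsim h$. We obtain
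\[
(\widetilde r-r)(x_0+he)\gtrsim\begin{cases}h^2,&\alpha<1,\\h^{1+\gamma}\ \text{ for every }\gamma>1-\vartheta,&\alpha\ge1,\end{cases}
\]
whereas $(\widetilde r-r)(x_0-he)=0$.

So for $\alpha<1$, the functions $r$ and $\widetilde r$ are not both $C^2$ near $x_0$. For $\alpha\ge1$ and $\gamma>1-\vartheta$, they are not both $C^{1,\gamma}$. This concludes the proof, since $\vartheta=1/2$ for $\alpha>1$, and $\vartheta\to1/2$ as $|p|\to\infty$ for $\alpha=1$.
\end{proof}

\appendix
\section{Basic facts on stable processes}\label{app}

Stopping times may depend on independent marks of the jumps and on independent random variables.

\begin{description}
\item[(A1) Exit estimates.] Let $\sigma$ be the exit time of $Z$ from $Q_\rho(z)$, and let $z'\in Q_{\rho/2}(z)$. Dynkin's formula for a bump function gives, for every stopping time $S$,
\[
\P_{z'}(\sigma\le S)\lesssim\rho^{-\alpha}\E_{z'}[S\wedge\sigma],\qquad\text{and hence}\qquad\E_{z'}[S\wedge\rho^\alpha]\lesssim\E_{z'}[S\wedge\sigma].
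\]
In the same way, $\P(\sup_{a\le s}|X_a-X_0|\ge\rho)\lesssim s\rho^{-\alpha}$.

\item[(A2) Compensation formula \cite{Ber}.] For measurable $\varphi\ge0$,
\[
\E\sum_{s\le S,\ X_s\ne X_{s-}}\varphi(s,X_s)=\E\int_0^S\!\!\int\varphi(s,y)J(y-X_s)\dd y\dd s .
\]

\item[(A3) Balls.] The process leaves a ball almost surely by a jump. Consider a ball of radius $\rho$, let $\delta(\cdot)$ be the distance to its boundary, and let $s\le C\rho^\alpha$. By \cite[Theorem 1.1]{CKS}, the killed transition density is comparable to
\[
\Big(1\wedge\frac{\delta(x)^{\alpha/2}}{\sqrt s}\Big)\Big(1\wedge\frac{\delta(y)^{\alpha/2}}{\sqrt s}\Big)\Big(s^{-d/\alpha}\wedge\frac s{|x-y|^{d+\alpha}}\Big).
\]

\item[(A4) Half-lines \cite{Sil}, {\cite[Ch.~VI, VIII]{Ber}}.] Let $Y$ be a real strictly $\alpha$-stable process with $\vartheta=\P(Y_1<0)\in(0,1)$. Then $y^{\alpha\vartheta}$ is invariant for $Y$ killed on leaving $(0,\infty)$.
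\end{description}

\end{document}
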